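\documentclass[11pt, oneside, letterpaper]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Ain}{A_{\mathrm{in}}}
\newcommand{\Aout}{A_{\mathrm{out}}}

\title[Jointly taut foliations and Anosov flows]{On $3$-manifolds admitting jointly taut foliations, and the existence of Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

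\begin{abstract}
In this article, we characterise the closed oriented $3$-manifolds that carry Anosov flows with orientable foliations. A hyperbolic $3$-manifold or a rational homology $3$-sphere carries such a flow if and only if it admits two transverse foliations which, for each choice of co-orientations, have a common closed transversal through every point. Equivalently, it admits a projectively Anosov flow with no torus tangent to either invariant plane field. For an arbitrary closed oriented $3$-manifold, we give a criterion in terms of two transverse contact structures and two exact $2$-forms.

The proofs remove the sinks and sources of a projectively Anosov flow one at a time, by modifications in solid tori which resemble handle slides and handle cancellations. The absence of invariant tori is used to choose the slides.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

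\section{Introduction}

A basic problem about co-oriented taut foliations is to understand when, and why, their Euler classes vanish. For manifolds with positive first Betti number it was raised by Yazdi \cite[Question 9.2]{Yaz20}. On a rational homology sphere, vanishing is what allows Thurston's universal circle action to be lifted to the real line \cite{CD03, BH19}, which gives the left-order predicted by the $L$-space conjecture \cite{BGW13}. Boyer, Gordon, Hu and McCoy \cite{BGHM25} have shown that this is a genuine restriction. They found many rational homology spheres which have co-orientable taut foliations, all of non-zero Euler class.

The Euler class of $\F$ is zero exactly when some co-oriented plane field is transverse to $T\F$. The main geometric source of such plane fields is an Anosov flow, whose stable and unstable foliations are taut and transverse to each other. It is natural to ask whether transverse taut foliations occur only in the presence of such a flow (cf.\ \cite{Thu97, BBP20, BFP25}).

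\begin{question}
\label{que: main}
If a closed hyperbolic $3$-manifold, or a rational homology $3$-sphere, admits two transverse co-oriented taut foliations, does it carry an Anosov flow?
\end{question}

Some form of tautness is needed, since every closed oriented $3$-manifold admits transverse foliations \cite{Har80, ADN12}. Earlier work on the question asks whether the intersection of the two foliations is itself modelled on an Anosov flow. This can fail because of Reeb annuli in the leaves, as Matsumoto and Tsuboi showed in unit tangent bundles \cite{MT01}. Positive results have been obtained by Fenley and Potrie \cite{FP23, FP25} and by Barbot, Fenley and Potrie \cite{BFP25}, under hypotheses which exclude such Reeb surfaces.

In this article, we answer Question \ref{que: main} affirmatively when the two foliations are taut simultaneously. We assume nothing about the dynamics of their intersection, and we do not try to preserve it.

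{\bf Convention}: Manifolds are closed, connected and oriented. Foliations have $C^1$ leaves and continuous tangent plane fields. Flows are smooth, and the invariant line bundles of Anosov and projectively Anosov flows are orientable.

\subsection{Transverse foliations}

Call two transverse co-orientable foliations {\it jointly taut} if, for each choice of their co-orientations, every point lies on a closed curve positively transverse to both.

\begin{theorem}
\label{thm: foliations}
Let $M$ be a hyperbolic $3$-manifold or a rational homology $3$-sphere. Then $M$ carries an Anosov flow if and only if it admits a jointly taut pair of foliations.
\end{theorem}

For $C^1$ foliations, joint tautness can fail only along a torus. We therefore obtain an analogue of Novikov's closed leaf theorem.

\begin{corollary}
\label{cor: novikov}
Let $M$ be a hyperbolic $3$-manifold or a rational homology $3$-sphere which carries no Anosov flow. If $\F_1$ and $\F_2$ are transverse co-oriented $C^1$ foliations on $M$, then some embedded torus is a union of leaves of $\F_1 \cap \F_2$. Further, $\F_1 \cap \F_2$ has no dense leaf.
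\end{corollary}

Two families of examples show how these results relate to the Euler class.

\begin{itemize}
\item For a Seifert fibred rational homology sphere with a co-orientable taut foliation, the criterion of \cite[\S 1.2]{BGHM25} for the Euler class to vanish says that the manifold is a fibrewise cover of the unit tangent bundle of a hyperbolic orbifold. Such a cover carries the lift of the geodesic flow. So here the Euler class is the only obstruction to a jointly taut pair.

\vspace{.2cm} \item For $|q| \geq 2$, the $1/q$-surgery on the figure eight knot is a hyperbolic integer homology sphere. It has co-orientable taut foliations \cite{Rob01}, all necessarily of zero Euler class, but no Anosov flow \cite{Yu23}. By Theorem \ref{thm: foliations}, none of these foliations belongs to a jointly taut pair.
\end{itemize}

\subsection{Projectively Anosov flows and contact structures}

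Let $X$ be a nowhere vanishing vector field on $M$, and let $\psi^t$ be the linear flow it induces on $N = TM/\R X$. Then $X$ is {\it projectively Anosov} if there are a continuous invariant splitting into line bundles $N = N^s \oplus N^u$ and constants $K, \lambda > 0$ such that
\[
\|\psi^t|N^s_w\| \leq K e^{-\lambda t}\, \|\psi^t|N^u_w\| \quad \text{for all } w \in M \text{ and } t \geq 0.
\]
We write $E^s$ and $E^u$ for the preimages of $N^s$ and $N^u$ in $TM$. These flows were introduced by Mitsumatsu \cite{Mit95} and by Eliashberg and Thurston \cite{ET98}. They exist on every $3$-manifold (see \cite{ADN12}), and they may have attracting and repelling closed orbits.

Asaoka \cite{Asa10} classified the projectively Anosov flows whose invariant plane fields are smooth; those without invariant tori are Anosov. In general the plane fields are only continuous, and a flow without invariant tori need not be Anosov. Bonatti, Bowden and Potrie \cite{BBP20} examined projectively Anosov flows as a possible source of new transverse taut foliations on hyperbolic manifolds. The next theorem shows that flows without invariant tori give no new manifolds.

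\begin{theorem}
\label{thm: no tori}
Let $M$ be a hyperbolic $3$-manifold or a rational homology $3$-sphere. If $M$ carries a projectively Anosov flow with no embedded torus tangent to $E^s$ or to $E^u$, then $M$ carries an Anosov flow.
\end{theorem}

The same argument gives a criterion valid for all $3$-manifolds.

\begin{theorem}
\label{thm: contact}
A $3$-manifold $M$ carries an Anosov flow if and only if there are a positive contact form $\alpha_+$ and a negative contact form $\alpha_-$ with transverse kernels, and exact $2$-forms $\omega_1$ and $\omega_2$, such that
\[
\alpha_+ \wedge \omega_1 > 0, \quad \alpha_- \wedge \omega_1 > 0, \quad \alpha_+ \wedge \omega_2 > 0, \quad \alpha_- \wedge \omega_2 < 0.
\]
\end{theorem}

The forward implication is essentially Mitsumatsu's \cite{Mit95}. Hozoori \cite{Hoz24} and Massoni \cite{Mas25} characterised when the flow along $\ker \alpha_+ \cap \ker \alpha_-$ is itself Anosov; their conditions are the case in which $\omega_1$ and $\omega_2$ are built from $d\alpha_+$ and $d\alpha_-$. In Theorem \ref{thm: contact} the $2$-forms are arbitrary and that flow need not be Anosov. The theorem is a counterpart for Anosov flows of Massoni's characterisation of taut foliations by contact pairs \cite{Mas24}. For the role of contact pairs in uniqueness questions, see \cite{BC26}.

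\begin{remark}
We do not settle Question \ref{que: main} for pairs which are taut but not jointly taut. For $C^1$ foliations, Corollary \ref{cor: novikov} reduces it to the case in which the intersection has an invariant torus.
\end{remark}

The proofs start from the density theorem of Arroyo and Rodriguez Hertz \cite{AR03}, which Asaoka's work also relies on. It reduces us to flows that are hyperbolic apart from finitely many sinks and sources. A sink with a single saddle on one side can be cancelled against that saddle, reversing the DA construction. To keep hyperbolicity while doing so we use large twists along a transverse annulus, an idea which goes back to Goodman \cite{Goo83} and is related to the gluing technique of \cite{BBY17}. The main difficulty is that a sink may have many saddles and sources on both sides. We slide these away until cancellation is possible, choosing each slide so that no invariant torus is created.

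\subsection*{Plan of the paper}
In \S \ref{sec: sinks} we describe a projectively Anosov flow near a sink and encode the absence of invariant tori by a system of weights. In \S \ref{sec: moves} we construct the two modifications, splitting and cancellation. They are used in \S \ref{sec: removal} to remove all sinks and sources. The results stated above are deduced in \S \ref{sec: proofs}.

\section{Sinks of projectively Anosov flows}
\label{sec: sinks}

\subsection{Cone fields}
The properties we consider are unaffected by time changes, which we make without comment. On a surface transverse to $X$ we identify $N$ with the tangent bundle of the surface. A projectively Anosov flow is Anosov precisely when $N^s$ is uniformly contracted and $N^u$ is uniformly expanded \cite[Proposition 1.1]{Doe87}.

A {\it cone field} is a family of closed convex sectors $C_w \subset N_w$, with angles bounded away from $0$ and $\pi$, such that $\psi^t(C) \subset C$ for all $t \geq 0$, and such that for some $t$ the inclusion is strict by a uniform margin. We allow discontinuities, provided that each orbit meets an open set on which $C$ is continuous. By the cone criterion \cite{New04}, $X$ is projectively Anosov if and only if it has a cone field. In that case $C$ contains one ray of $N^u$ and meets $N^s$ only in $0$.

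A projectively Anosov flow has continuous cone fields, and pushing one forward by $\psi^t$ makes it as narrow as we please. Being projectively Anosov is a $C^1$-open condition, and $E^s$ and $E^u$ vary continuously with $X$.

\subsection{Prepared flows}
A {\it tube} about a closed orbit $a$ is a solid torus neighbourhood with coordinates $(x,y,z) \in D^2 \times \R/\Z$ in which $X$ is a positive multiple of
\[
-\lambda x\, \partial_x - \mu y\, \partial_y + \partial_z, \qquad 0 < \lambda < \mu.
\]
We then call $a$ a {\it sink}. A {\it source} is a sink of $-X$. The {\it basin} of a sink or source is the union of the orbits which meet its tube.

We say that $X$ is {\it prepared} if it is projectively Anosov and has finitely many sinks and sources, with disjoint tubes, such that $N^s$ is uniformly contracted and $N^u$ is uniformly expanded over the compact set
\[
\Lambda = M \setminus (\text{basins of the sinks and sources}).
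\]
It is enough that every invariant measure on $\Lambda$ have a negative exponent on $N^s$ and a positive exponent on $N^u$. The closed orbits in $\Lambda$ are called {\it saddles}. A prepared flow with no sinks and no sources is Anosov.

\begin{lemma}
\label{lem: prepared}
Every projectively Anosov vector field is a $C^1$-limit of prepared ones.
\end{lemma}

\begin{proof}
By \cite[Theorem A]{AR03}, a vector field on a closed $3$-manifold can be $C^1$-approximated by one which is uniformly hyperbolic with no cycles, or has a homoclinic tangency, or has a singular cycle. Near $X$ there are no zeros. There are no tangencies either, because the stable and unstable manifolds of a closed orbit of saddle type are tangent to the transverse plane fields $E^s$ and $E^u$. So the first case occurs. It is an open condition, so we may take the approximation to be smooth.

The multipliers of each of the finitely many attracting or repelling closed orbits are positive and distinct, since the splitting is dominated and orientable. After a small perturbation they are non-resonant, and Sternberg's theorem \cite{Ste58} provides tubes. On every other basic set the hyperbolic splitting of $N$ consists of two lines, which must be $N^s$ and $N^u$. Each invariant measure on $\Lambda$ is supported on these basic sets.
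\end{proof}

\begin{lemma}
\label{lem: leaves}
Let $X$ be prepared.
\begin{enumerate}
\item[\rm (1)] Away from the sinks, $E^u$ is $C^1$ and is tangent to a foliation $\W$.
\item[\rm (2)] The basin of each source is a union of leaves of $\W$.
\item[\rm (3)] Each leaf of $\W$ is a plane, or an open annulus containing exactly one closed orbit. This orbit is a saddle or a source, and the holonomy of $\W$ along it is hyperbolic.
\end{enumerate}
\end{lemma}

\begin{proof}
The complement of the open tubes of the sinks is compact and backward invariant. Its invariant measures are supported on $\Lambda$ and the sources, so $N^u$ is uniformly expanded along orbit segments in it. The graph transform whose fixed section is $N^u$ contracts fibres at the rate $\|\psi^t|N^s\| / \|\psi^t|N^u\|$. The product of this rate with the expansion of the backward flow tends to zero exponentially. Hence $N^u$ is $C^1$ by the section theorem \cite[Theorem 3.5]{HPS77}. An invariant $C^1$ plane field containing $X$ is integrable, which proves (1).

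Points on a leaf have asymptotic backward orbits, which gives (2). The leaves in the basin of a source can be read off from the linear model. The other leaves are unstable manifolds of orbits in $\Lambda$, for which (3) is standard \cite{FH19}. The derivative of the holonomy is the multiplier of the closed orbit on $N^s$.
\end{proof}

A saddle or source $o$ cuts its leaf of $\W$ into two annuli, the {\it unstable half-leaves} of $o$. We say that a half-leaf {\it lands} on a sink if it is contained in the basin of that sink. Applying this to $-X$, we obtain the {\it stable half-leaves} of saddles and sinks, which may land on sources.

\subsection{The boundary of a tube}
\label{subsec: boundary}
Let $X$ be prepared and let $T$ be the boundary of the tube of a sink $a$. The two circles $x = 0$ are the traces on $T$ of the stable half-leaves of $a$. They cut $T$ into the {\it left side} $x < 0$ and the {\it right side} $x > 0$ of $a$.

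On the tube, $N^s$ is spanned by $\partial_y$, so $E^s$ is the kernel of $\omega = dx + \lambda x\, dz$. We orient $N^u$ so that $\omega$ is positive on it. Note that
\begin{equation}
\label{eqn: one side}
\text{a closed curve in $T$ transverse to $N^s$ lies in one side of $a$,}
\end{equation}
because it could cross the circles $x = 0$ only with $x$ increasing, or only with $x$ decreasing.

\begin{lemma}
\label{lem: tube}
The foliation of $T$ tangent to $N^u$ has the following properties.
\begin{enumerate}
\item[\rm (1)] It has finitely many closed leaves, all hyperbolic. They are the traces of the half-leaves which land on $a$.
\item[\rm (2)] Each side contains an odd number of closed leaves. Those on the right run in the direction of $a$, and those on the left run in the opposite direction.
\item[\rm (3)] There are smooth coordinates $(h, \zeta) \in (\R/\Z)^2$ on $T$ such that the closed leaves are level circles of $h$ and $N^u$ is transverse to all other level circles. Further, $\zeta$ increases along the levels in the direction of $a$, and the curves on which $\zeta$ is constant are meridians.
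\end{enumerate}
\end{lemma}

\begin{proof}
A closed leaf is a closed curve transverse to $X$ inside a leaf of $\W$. By the Poincar\'e--Hopf theorem it is essential there. It therefore lies in a half-leaf and meets every orbit of that half-leaf, which consequently lands on $a$. Conversely, a half-leaf which lands on $a$ meets $T$ in a closed leaf. The closed leaves are hyperbolic by Lemma \ref{lem: leaves}, so they are finite in number.

Leaves enter the right side through both of its boundary circles and leave the left side through both. By the Poincar\'e--Bendixson theorem each side contains closed leaves. They are alternately attracting and repelling, and the two outermost ones in a side are of the same type, so their number is odd. Along a closed leaf the form $\omega/x = d\log|x| + \lambda\, dz$ has the sign of $x$. Integrating it gives the last claim of (2).

A hyperbolic closed leaf has tubular coordinates in which the nearby parallel circles are transverse to the foliation. The complement of small neighbourhoods of the closed leaves consists of annuli which all leaves cross from one boundary circle to the other. Over these annuli we extend $h$ as a function strictly monotone along the leaves. This proves (3).
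\end{proof}

By (1) and (\ref{eqn: one side}), a half-leaf which lands on $a$ lands on a definite side. Number the closed leaves from top to bottom as $\ell_1, \dots, \ell_k$ on the left and $m_1, \dots, m_n$ on the right. Their complement in $T$ consists of open annuli, which we call {\it wedges}. Write them as
\[
P_0, P_1, \dots, P_k \ \text{ on the left}, \qquad Q_0, Q_1, \dots, Q_n \ \text{ on the right},
\]
where $\ell_i$ separates $P_{i-1}$ from $P_i$ and $m_j$ separates $Q_{j-1}$ from $Q_j$. Here $P_0 = Q_0$ contains the upper circle $x = 0$, and $P_k = Q_n$ contains the lower one. Viewed in the $(x,y)$-plane, the leaves cross $P_0$ clockwise. Since the direction changes at each closed leaf, they cross the wedges of even index clockwise and those of odd index anticlockwise.

\begin{remark}
\label{rem: stable}
The section theorem also shows that $N^u|T$ varies continuously in the $C^1$ topology when $X$ is perturbed smoothly. Since the closed leaves are hyperbolic, a small smooth perturbation supported away from the tubes does not change which half-leaves land on which sides, for sinks or for sources.
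\end{remark}

\subsection{Cycles and weights}
Write $\bar\sigma$ for the side opposite to a side $\sigma$. A saddle or source {\it joins} $\sigma$ to $\sigma'$ if its two unstable half-leaves land on these sides, which may coincide. An {\it unstable cycle} is a cyclic sequence of closed orbits $o_i$ and sides $\sigma_i$ such that $o_i$ joins $\bar\sigma_{i-1}$ to $\sigma_i$.

A half-leaf which lands on a sink extends to a $C^1$ annulus tangent to $E^u$ with that sink in its boundary, as one sees in the linear model. Two such annuli on opposite sides fit together along the sink. Thus {\it an unstable cycle determines an immersed $C^1$ torus tangent to $E^u$}.

A {\it weight on the sinks} is a real function $G$ on the set of their sides such that
\[
G(\bar\sigma) = -G(\sigma), \qquad G(\sigma) + G(\sigma') > 0 \ \text{ whenever $\sigma$ is joined to $\sigma'$.}
\]
{\it Stable cycles} and {\it weights on the sources} are the corresponding notions for $-X$.

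\begin{lemma}
\label{lem: weight}
There is a weight on the sinks if and only if there is no unstable cycle. The weight can be chosen so that $|G|$ takes distinct non-zero values on distinct sinks.
\end{lemma}

\begin{proof}
Summing the inequalities around a cycle would give $0 > 0$. Conversely, form a directed graph whose vertices are the sides, with arrows $\bar\sigma \to \sigma'$ and $\bar\sigma' \to \sigma$ whenever $\sigma$ is joined to $\sigma'$. If there is no unstable cycle, this graph has no directed cycle, so some function $f$ increases along all arrows. Then $G(\sigma) = f(\sigma) - f(\bar\sigma)$ is a weight. The last claim follows by perturbing $G$.
\end{proof}

Now let $H$ be a weight on the sources, and let $V$ be a wedge of a sink $a$. Suppose that $V$ is contained in the basin of a source $r$. Flowing backwards sends the level circles in $V$ to closed curves transverse to $N^u$ on the boundary of the tube of $r$. By (\ref{eqn: one side}) for $-X$, and because $V$ is connected, they all lie in one side of $r$. We define $H(V)$ to be the weight of that side. If $V$ is not contained in the basin of a source, we set $H(V) = +\infty$.

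\begin{lemma}
\label{lem: wedges}
Let $V$ and $V'$ be wedges of $a$.
\begin{enumerate}
\item[\rm (1)] If a closed curve in $V$ transverse to $N^u$ lies in the basin of a source, then it flows back into a side of weight $H(V)$.
\item[\rm (2)] If $V$ and $V'$ are separated by a closed leaf belonging to a source, then both lie in its basin and $H(V) + H(V') = 0$.
\item[\rm (3)] If they are separated by a closed leaf belonging to a saddle, then $H(V) + H(V') > 0$.
\item[\rm (4)] $H(P_0) + H(P_k) > 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The curve in (1) meets every leaf in $V$, so $V$ lies in the basin by Lemma \ref{lem: leaves}(2). In (2), every leaf in $V$ or $V'$ accumulates on the closed leaf, so both wedges lie in the basin. They flow back to opposite sides of the source.

For (3) we may assume that both values are finite. Let $o$ be the saddle. In backward time, the points of $V$ near the closed leaf pass close to $o$ and then follow one of its stable half-leaves, while those of $V'$ follow the other. Every point of the first half-leaf lies on a leaf of $\W$ which meets $V$. So this half-leaf lands, and it lands on the side defining $H(V)$. The same holds for $V'$, and (3) follows because $H$ is a weight. Part (4) is the weight inequality for the two stable half-leaves of $a$.
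\end{proof}

\section{Splitting and cancelling sinks}
\label{sec: moves}

\subsection{Splitting a sink}
We keep the notation of \S \ref{subsec: boundary}.

\begin{proposition}
\label{prop: split}
Let $a$ be a sink of a prepared flow $X$ with $k, n \geq 3$, and let $i$ be even with $2 \leq i \leq k-1$. There is a prepared flow $X'$ on $M$, equal to $X$ outside the tube of $a$, whose closed orbits in that tube are two sinks $a_0, a_1$ and a saddle $s$, with the following properties.
\begin{enumerate}
\item[\rm (1)] The left side of $a_0$ receives $\ell_{i+1}, \dots, \ell_k$. Its right side receives $m_2, \dots, m_n$ and one unstable half-leaf of $s$.
\item[\rm (2)] The left side of $a_1$ receives $\ell_1, \dots, \ell_i$ and the other unstable half-leaf of $s$. Its right side receives only $m_1$.
\item[\rm (3)] The stable half-leaves of $a_0$, $s$ and $a_1$ meet $T$ in closed curves transverse to $N^u$. These lie in $P_i$ and $P_k$, in $P_i$ and $Q_1$, and in $P_0$ and $Q_1$ respectively.
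\end{enumerate}
\end{proposition}

\begin{proof}
Let $g(x)$ have simple zeros at $-1, 0, 1$ and no others, be affine near $\pm 1$, and equal $-x$ for large $|x|$. Choose $\mu > 0$ with $g' > -\mu$. The vector field
\[
Y = g(x)\, \partial_x - \mu y\, \partial_y + \partial_z
\]
points into $D \times \R/\Z$ when $D$ is a large round disk. Its closed orbits are sinks $a_0$ and $a_1$ at $x = -1$ and $x = 1$, and a saddle $s$ at $x = 0$. The forms $\omega_g = dx - g\, dz$ and $\theta = dy + \mu y\, dz$ annihilate $Y$ and satisfy $L_Y \omega_g = g' \omega_g$ and $L_Y \theta = -\mu \theta$. Hence each family of sectors $|\theta| \leq R\, \omega_g$ is strictly invariant.

We replace the tube of $a$ by this model. Going clockwise around $\partial D$ from its leftmost point, we meet three upper points with $x = -1, 0, 1$ and then three lower points with $x = 1, 0, -1$. Identify $\partial D$ with the circle of values of $h$ so that these six points fall in
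\[
P_i,\ P_i,\ P_0,\ Q_1,\ Q_1,\ P_k
\]
respectively. Then $\ell_{i+1}, \dots, \ell_k$ lie in $x < -1$, the leaves $\ell_1, \dots, \ell_i$ lie in $0 < x < 1$, the leaf $m_1$ lies in $x > 1$, and $m_2, \dots, m_n$ lie in $-1 < x < 0$. In particular $g > 0$ on every $\ell_j$ and $g < 0$ on every $m_j$.

Complete the gluing by $z = \zeta + \tau(h)$, for a real function $\tau$ to be chosen. This preserves meridians, so the resulting manifold is $M$. If $e = (e_h, e_\zeta)$ is a positive section of $N^u|T$, then
\[
\omega_g(e) = x'(h)\, e_h - g \cdot \bigl(e_\zeta + \tau'(h)\, e_h\bigr).
\]
We claim that this can be made positive everywhere. On a closed leaf, $e_h = 0$ and $g\, e_\zeta < 0$ by Lemma \ref{lem: tube}(2), so any value of $\tau'$ works. On the six marked levels, $g = 0$. The upper ones lie in wedges of even index and the lower ones in wedges of odd index, so $x' e_h > 0$ and again any value works. On every other level $g\, e_h$ has a constant non-zero sign, and all sufficiently large values of $\tau'$ of the opposite sign work.

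These conditions on $\tau'$ are open and convex, so a partition of unity gives a smooth solution. Both signs of $g\, e_h$ occur, so we can also arrange that $\int \tau' = 0$. This proves the claim.

Choose a cone field for $X$ narrow enough that $\omega_g$ is positive on it along $T$. Use it outside the tube, and use the sectors $|\theta| \leq R\, \omega_g$, with $R$ large, inside. This is a cone field for $X'$. The invariant measures of $X'$ are those of $X$, with $a$ replaced by $a_0$, $s$ and $a_1$, so $X'$ is prepared. The bundle $N^u$ is unchanged outside the tube, since it depends only on backward orbits. Properties (1)--(3) can now be read off from the model.
\end{proof}

\subsection{Cancelling a sink against a saddle}

\begin{proposition}
\label{prop: cancel}
Let $a$ be a sink of a prepared flow $X$. Suppose that its right side receives a single half-leaf, that this belongs to a saddle $s$, and that the other unstable half-leaf of $s$ does not land on $a$. Then there is a prepared flow $X'$ on $M$ with the same sources as $X$, and the same sinks except for $a$, which has the following properties.
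\begin{enumerate}
\item[\rm (1)] The half-leaves which landed on sinks other than $a$, and do not belong to $s$, land on the same sides as before. If the other half-leaf of $s$ landed on a side $\sigma$, then the half-leaves which landed on the left side of $a$ now land on $\sigma$. No other unstable half-leaf of $X'$ lands.
\item[\rm (2)] If $X$ has no stable cycle, then neither does $X'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\ell_1, \dots, \ell_k$ and $m$ be the closed leaves on $T$. By Remark \ref{rem: stable} we may perturb $X$ near $s$ so that its multipliers are non-resonant. Sternberg's theorem then gives a small box $|x|, |y| \leq 1$ about $s$ on which $X$ is a positive multiple of
\[
\lambda x\, \partial_x - \mu y\, \partial_y + \partial_z, \qquad \lambda, \mu > 0,
\]
with the half-leaf through $m$ in $x < 0$. From now on $(x,y,z)$, $\lambda$ and $\mu$ refer to this box. Put $\rho = \mu/\lambda$.

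\medskip
{\bf Step 1. A solid torus containing $a$ and $s$.}
For small $\delta$, consider the two annuli $S_\pm = \{y = \pm 1,\ |x| \leq \delta\}$. Their points with $x < 0$ flow to $T$, where together with $m$ they fill a thin neighbourhood of $m$. Their points with $x > 0$ flow to the annulus $\Aout = \{x = 1,\ |y| \leq \delta^\rho\}$ by the map
\begin{equation}
\label{eqn: passage}
\Phi(x, \pm 1, z) = \bigl(\pm x^\rho,\ z - \lambda^{-1} \log x\bigr),
\end{equation}
written in the coordinates $(y,z)$ on $\Aout$.

Remove that neighbourhood of $m$ from $T$, and slide the two ends of the remaining annulus backwards along the flow until they join $S_+$ and $S_-$. This gives an annulus $\Ain$ transverse to $X$. The annuli $\Ain$ and $\Aout$, together with two annuli of orbit segments joining their boundaries, bound a solid torus $W$ containing $a$ and $s$. The components of $\partial \Ain$ are longitudes of $W$.

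We take the box and $\delta$ so small that $W$ misses the other tubes, and so that every other half-leaf which lands, together with its closed orbit, stays out of $W$ until it reaches the boundary of a tube. The exception is the second half-leaf of $s$. If it lands, we arrange that it leaves $W$ through $\Aout$ and does not return.

Reverse the orientation of $N^u$ used in \S \ref{subsec: boundary}, and let $e$ be a positive section. The $\ell_j$ now run in the direction of $a$, the leaf $m$ runs against it, and the leaves near $m$ move away from $m$. It follows that $dx(e) < 0$ on $S_\pm$, so that $e$ points into $\Ain$ along both boundary circles. Hence the form $dx - \lambda x\, dz$, which annihilates $X$, is negative on $N^u$ along the local unstable manifold of $s$. So the circle $y = 0$ in $\Aout$ runs in the direction of $s$, and $m$ runs against it. In particular $a$ and $s$ have the same direction in $W$.

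As in Lemma \ref{lem: tube}(3), choose coordinates $(h, \zeta)$ on $\Ain$ in which the $\ell_j$ are level circles and $N^u$ is transverse to all other level circles. We may suppose that on $S_\pm$ we have $\zeta = z$, and that $h$ is $x$ or $-x$ plus a constant. By the previous paragraph, $e_\zeta > 0$ on each $\ell_j$. Let $\nu(h)$ be the sign of $e_h$. It takes opposite values at the two ends of $\Ain$.

\medskip
{\bf Step 2. The modification.}
We replace $W$ by $\Ain \times [0,1]$, with the flow along the second factor, attached to $\Aout$ by a diffeomorphism
\[
\Phi'(h, \zeta) = \bigl(\eta(h),\ \zeta + \tau(h)\bigr)
\]
which agrees with $\Phi$ near $\partial \Ain$. By (\ref{eqn: passage}), the map $\Phi$ has this form where it is defined, with
\begin{equation}
\label{eqn: old twist}
\nu \tau' = \frac{1}{\lambda x}, \qquad |\eta'| = \rho x^{\rho - 1}.
\end{equation}
We choose $\eta$ and $\tau$ after some preliminary choices, whose order matters.

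Fix a continuous cone field $C_0$ for $X$, and a metric on $N$ which is the coordinate metric on $\Ain$ and on $\Aout$. There are $K \geq 1$ and $\lambda_0 > 0$ such that, along any orbit segment of length $t$ which avoids the open tubes, and for any unit vector $v \in C_0$,
\begin{equation}
\label{eqn: old estimate}
|\psi^t v| \geq K^{-1} e^{\lambda_0 t}, \qquad \frac{|\det \psi^t|}{|\psi^t v|} \leq K e^{-\lambda_0 t}.
\end{equation}
Choose $t_0$ with $e^{\lambda_0 t_0/2} \geq 4K$.

Let $\ell$ be a closed leaf of $N^u$ on $\Ain$ or on the boundary of the tube of another sink, and let $o$ be the closed orbit to which it belongs. Choose an annular neighbourhood $B_\ell$ of $\ell$, made of level circles, so thin that the following hold.
\begin{enumerate}
\item[(a)] If $o$ is a source, the backward orbits of $B_\ell$ converge to $o$ without meeting $W$.
\item[(b)] If $o \neq s$ is a saddle, each component of $B_\ell \setminus \ell$ flows back past $o$, without meeting $W$, into an annulus transverse to $X$ which is foliated by circles transverse to $C_0$.
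\item[(c)] If $o = s$, then $B_\ell$ flows back into $\Aout$ without meeting $W$ earlier.
\item[(d)] If $\ell \subset \Ain$, then $|e_h| < e_\zeta$ on $B_\ell$, and the backward orbits of $B_\ell$ stay out of $W$ for time $t_0$.
\end{enumerate}
In (b) we use a thin annulus about a circle in a stable half-leaf of $o$. Such a circle is tangent to $E^s$, hence transverse to $C_0$. Choose smaller neighbourhoods $B'_\ell \subset \operatorname{int} B_\ell$ of the same kind. Let $B$ and $B'$ be the unions of the $B_\ell$ and of the $B'_\ell$ contained in $\Ain$.

Next choose a continuous cone field $C \subset C_0$ so narrow that it is transverse to all level circles outside the interiors of the $B'_\ell$, and that $|v_h| \leq v_\zeta$ for $v \in C$ over $B$. There are $c, \kappa \in (0,1]$ such that
\begin{itemize}
\item $\nu v_h \geq c|v|$ for $v \in C$ over $\Ain \setminus B'$, and
\item the sector $|v_y| \leq \kappa v_z$ lies in the interior of $C$ near the circle $y = 0$ of $\Aout$.
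\end{itemize}
Choose $L$ with $cL - 1 \geq 2K/\kappa$.

Finally, choose $\epsilon \in (0, \delta)$ so small that the sector lies in the interior of $C$ throughout $\Aout^\epsilon = \{|y| \leq \epsilon^\rho\}$, and that (\ref{eqn: old twist}) gives $\nu\tau' > L(1 + |\eta'|)$ for $0 < x \leq \epsilon$. If the second half-leaf of $s$ lands on $\sigma$, we also require that $\Aout^\epsilon$ flow into $\sigma$ without returning to $W$.

Let $\Ain^\epsilon$ be the annulus obtained from $\Ain$ by deleting the parts of $S_\pm$ on which $x > \epsilon$. We take $\Phi' = \Phi$ outside $\Ain^\epsilon$ and near its boundary. Extend $\eta$ over $\Ain^\epsilon$ as a diffeomorphism with $|\eta'| \leq \kappa/4K$ on $B$. Then extend $\tau$ so that
\[
\tau' = 0 \ \text{ on } B', \qquad \nu\tau' \geq 0 \ \text{ on } B, \qquad \nu\tau' \geq L(1 + |\eta'|) \ \text{ on } \Ain^\epsilon \setminus B.
\]

Since $\nu$ takes both signs on $\Ain^\epsilon \setminus B$, these conditions allow $\int \tau'$ to have any prescribed value. We can therefore match $\Phi$ at both ends, and we remain free to add any integer to $\int \tau'$. The meridians of $W$ and of $\Ain \times [0,1]$ each meet a component of $\partial \Ain$ once, so they differ by a multiple of that curve. Adding $1$ to $\int \tau'$ changes this multiple by $\pm 1$. We choose the integer so that the meridians agree. The new manifold is then $M$, and we call the new flow $X'$.

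\medskip
{\bf Step 3. The flow $X'$ is prepared.}
Let $v \in C$ be a unit vector at a point of $\Ain^\epsilon$. Then
\[
D\Phi'(v) = (\eta' v_h,\ v_\zeta + \tau' v_h), \qquad |\det D\Phi'| = |\eta'|.
\]
Off $B$, the second component is at least $(cL - 1)(1 + |\eta'|) \geq 2K(1 + |\eta'|)/\kappa$. On $B$ it is at least $v_\zeta$, which is at least $1/2$. In both cases $D\Phi'(v)$ lies in the sector $|v_y| \leq \kappa v_z$, and hence in $C$. We also obtain
\begin{equation}
\label{eqn: new estimate}
|D\Phi'(v)| \geq \begin{cases} 2K & \text{off } B, \\ 1/2 & \text{on } B, \end{cases}
\qquad \frac{|\det D\Phi'|}{|D\Phi'(v)|} \leq \frac{1}{2K}.
\end{equation}
Using $C$ outside $W$, and pushing it forward from $\Ain$ inside, we get a cone field for $X'$. So $X'$ is projectively Anosov. Outside the interior of $W$, its unstable bundle lies in $\pm C$ and its stable bundle meets $C$ only in $0$.

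Consider an orbit of $X'$ which avoids the remaining tubes. It consists of orbit segments of $X$ which avoid all the open tubes, separated by passages from $\Ain^\epsilon$ to $\Aout^\epsilon$ of bounded duration. Take one such segment, of length $t$, together with the passage that follows it. If the passage starts in $B$, then $t \geq t_0$ by (d). So in either case (\ref{eqn: old estimate}) and (\ref{eqn: new estimate}) show that vectors in $C$ are expanded by a factor of at least $2e^{\lambda_0 t/2}$. They also show that the determinant divided by this expansion is at most $\frac12 e^{-\lambda_0 t}$.

Along any orbit segment, the determinant divided by the expansion of the unstable bundle equals the rate of change of the stable bundle, up to a bounded factor. Thus the unstable bundle is uniformly expanded and the stable bundle is uniformly contracted along these orbits. This shows that $X'$ is prepared.

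\medskip
{\bf Step 4. Proof of (1).}
The half-leaves listed in (1) do land as stated, by the choices of $W$ and $\epsilon$. Conversely, let $\ell'$ be a closed leaf of the unstable bundle of $X'$ on the boundary of the tube of a sink. It lies in one side and is tangent to $\pm C$, so it cannot cross a level circle transverse to $C$. Hence it lies in some $B_\ell$. If $\ell$ belongs to $s$, then by (c) the curve $\ell'$ flows back to a closed leaf on $\Aout$, and so to one on $\Ain$. For the same reason, this leaf lies in some $B_{\ell_j}$.

It remains to show that if $\ell$ belongs to an orbit $o \neq s$, then $\ell$ is the only closed leaf of the new bundle in $B_\ell$. If $o$ is a source, the old and new unstable bundles agree on $B_\ell$ by (a). If $o$ is a saddle, another closed leaf would be disjoint from $\ell$. By (b) it would flow back to a closed curve tangent to $\pm C_0$ in an annulus foliated by circles transverse to $C_0$, which is impossible.

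\medskip
{\bf Step 5. Proof of (2).}
Let $\Sigma$ be the immersed torus determined by a stable cycle of $X'$. Suppose that it meets $\Aout^\epsilon$. The intersection is a compact $1$-manifold tangent to the stable bundle. It is transverse to the circles on which $y$ is constant, because these are tangent to $C$. So it crosses all of them, and in particular it meets $\Phi'(\ell_1)$.

Thus $\Sigma$ contains a point of an unstable half-leaf. But every non-periodic point of $\Sigma$ flows back into a side of a source, and so lies on no unstable half-leaf. This contradiction shows that $\Sigma$ misses $\Aout^\epsilon$. The two flows therefore agree near $\Sigma$, and the cycle is a stable cycle of $X$.
\end{proof}

\section{Removing sinks and sources}
\label{sec: removal}

The results of the introduction all follow from the next theorem.

\begin{theorem}
\label{thm: no cycles}
If $M$ carries a prepared flow with no stable cycle and no unstable cycle, then $M$ carries an Anosov flow.
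\end{theorem}

\subsection{Choosing a slide}
Let $X$ be a prepared flow with no cycles of either kind. By Lemma \ref{lem: weight}, there are weights $G$ on the sinks and $H$ on the sources, and we take them to be generic as in that lemma. Fix a sink $a$, and set $p_i = H(P_i)$ and $q_j = H(Q_j)$. Thus $p_0 = q_0$ and $p_k = q_n$.

\begin{lemma}
\label{lem: slide}
Suppose that $k, n \geq 3$. After exchanging left and right if necessary, $m_1$ belongs to a saddle and there is an even $i$ with $2 \leq i \leq k-1$ such that
\[
p_i + q_1 > 0 \qquad \text{and} \qquad p_i + p_k > 0.
\]
\end{lemma}

\begin{proof}
We use Lemma \ref{lem: wedges} throughout. No closed orbit joins the two sides of $a$, since their weights add up to zero. Two closed leaves which bound the same wedge cannot belong to different sources. Hence at least one of $\ell_1, m_1$ belongs to a saddle, and so does at least one of $\ell_k, m_n$.

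Suppose first that one of $\ell_1, m_1$, say $\ell_1$, belongs to a source. Then $m_1$ belongs to a saddle, and $p_2 \geq -p_1 = p_0$. Since $p_0 + q_1 > 0$ and $p_0 + p_k > 0$, we can take $i = 2$.

Now suppose that both belong to saddles. Let $\beta$ be the largest of the $p_i$ and $q_j$ with even indices $i, j \geq 2$. One of $p_{k-1} + p_k$ and $q_{n-1} + p_k$ is positive, so $\beta + p_k > 0$. Also,
\[
\beta + p_1 \geq p_2 + p_1 \geq 0, \qquad \beta + q_1 \geq q_2 + q_1 \geq 0.
\]
We may assume that $\beta$ is attained on the left. If $\beta + q_1 > 0$ we are done. Otherwise $\beta = q_2 = -q_1$, so $m_2$ belongs to a source and $\beta$ is also attained on the right. If $\beta + p_1 > 0$ we are done after exchanging left and right.

In the remaining case $\beta = p_2 = -p_1$, so $\ell_2$ also belongs to a source. The two sources have the same value of $|H|$, namely $|\beta|$, and therefore coincide. This source joins the two sides of $a$, a contradiction.
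\end{proof}

\subsection{Proof of Theorem \ref{thm: no cycles}}

\begin{proposition}
\label{prop: one sink}
Let $X$ be a prepared flow on $M$ with no stable or unstable cycle and with at least one sink. Then there is a prepared flow on $M$ with no stable or unstable cycle, with the same sources, and with one sink fewer.
\end{proposition}

\begin{proof}
We first check that cancellation preserves the hypotheses. Suppose that one side of a sink $a$, say the right side $\sigma_R$, receives a single half-leaf, and let $\sigma_L$ be the left side. Then $n = 1$, so the half-leaf belongs to a saddle $s$ by Lemma \ref{lem: wedges}(2) and (4). As $s$ cannot join $\sigma_R$ to $\sigma_L$, Proposition \ref{prop: cancel} applies, and the new flow has no stable cycle.

Moreover, $G$ restricts to a weight on the remaining sinks. Indeed, the only half-leaves which land in a new place have moved from $\sigma_L$ to a side $\sigma$ which was joined to $\sigma_R$, and
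\[
G(\sigma) > -G(\sigma_R) = G(\sigma_L).
\]
So the new flow has no unstable cycle. This proves the proposition if $k = 1$ or $n = 1$.

Suppose then that $k, n \geq 3$. Split $a$ as in Proposition \ref{prop: split}, using the index $i$ given by Lemma \ref{lem: slide}. The stable half-leaves of the old orbits other than $a$ are unchanged. By Proposition \ref{prop: split}(3) and Lemma \ref{lem: wedges}(1), the weight inequalities for the new orbits $a_0$, $s$ and $a_1$ are
\[
p_i + p_k > 0, \qquad p_i + q_1 > 0, \qquad p_0 + q_1 > 0.
\]
The first two hold by the choice of $i$, and the third because $m_1$ belongs to a saddle. So $H$ is still a weight on the sources.

Give the right sides of $a_1$ and $a_0$ the weights $G(\sigma_R)$ and $G(\sigma_R) + \delta$, where $\delta > 0$ is small. The weights of the two sides joined by $s$ add up to $\delta$, and the other inequalities persist. So this defines a weight on the new sinks. The right side of $a_1$ receives only $m_1$, and we cancel $a_1$ against the saddle $o$ to which $m_1$ belongs.

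The result is a prepared flow with no cycles and with as many sinks as $X$, in which $a_0$ has taken the place of $a$. We call this operation a {\it slide from the left}. Since $o$ did not join $\sigma_R$ to $\sigma_L$, Proposition \ref{prop: cancel}(1) shows that the left side of $a_0$ now receives exactly $k - i < k$ half-leaves. Its right side receives exactly $n$, unless $o$ joined $\sigma_R$ to itself. That can happen only if $G(\sigma_R) > 0$.

Let $n_-$ and $n_+$ be the numbers of half-leaves landing on the sides of $a$ of negative and of positive weight. For small $\delta$, a slide does not change which side is which. A slide from the negative side decreases $n_-$. A slide from the positive side decreases $n_+$ and leaves $n_-$ unchanged. So $(n_-, n_+)$ decreases lexicographically. We repeat the operation, choosing $H$ afresh each time. After finitely many slides one side receives a single half-leaf, and we cancel the sink.
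\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: no cycles}]
Repeated use of Proposition \ref{prop: one sink} gives a prepared flow with no cycles and no sinks. Its time reversal is prepared, has no cycles, and has no sources. Applying the proposition to this flow, we remove its sinks without creating sources. The resulting prepared flow has neither, so it is Anosov.
\end{proof}

\section{Transverse foliations and contact structures}
\label{sec: proofs}

\subsection{Flows without invariant tori}
If $M$ is hyperbolic or a rational homology sphere, then every map of a torus to $M$ is null-homologous. In the hyperbolic case this is because the map factors through a circle up to homotopy.

\begin{lemma}
\label{lem: net}
Let $M$ be hyperbolic or a rational homology sphere, and let $\mathcal{P}$ be a compact set of co-oriented tangent planes of $M$. Suppose that every point lies on a closed curve which is positively transverse to all the planes of $\mathcal{P}$ based on it. Then $\mathcal{P}$ has a neighbourhood which does not contain all the tangent planes of any co-oriented immersed $C^1$ torus.
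\end{lemma}

\begin{proof}
Let $\gamma_w$ be such a curve through $w$. It is positively transverse to the planes in some neighbourhood $\mathcal{P}_w$ of $\mathcal{P}$. In coordinates near $w$ in which $\gamma_w$ is vertical, we may assume that these planes have bounded slope. So $w$ has a neighbourhood $U_w$ such that any closed immersed surface which is tangent to $\mathcal{P}_w$ and meets $U_w$ also meets $\gamma_w$.

Cover $M$ by finitely many $U_w$ and intersect the corresponding $\mathcal{P}_w$. A closed surface tangent to this neighbourhood has positive intersection number with some $\gamma_w$. It is therefore not null-homologous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: no tori}]
Co-orient $E^u$ and fix $w \in M$. Let $R$ be the open set of endpoints of non-constant paths which start at $w$ and are positively transverse to $E^u$. We claim that $w \in R$.

If not, $\partial R$ is non-empty. In a small flow box of a vector field transverse to $E^u$, the set $R$ is the region above a graph. At a point $w'$ of this graph, the nearby points lying a definite angle above $E^u_{w'}$ are in $R$, and those lying a definite angle below it are outside the closure of $R$. So the graph is differentiable, with tangent plane $E^u$. Thus $\partial R$ is a closed co-oriented $C^1$ surface tangent to $E^u$. It is also tangent to the nowhere vanishing field $X$, so its components are tori. This contradicts the hypothesis.

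Hence every point lies on a closed transversal to $E^u$, and similarly to $E^s$. By Lemma \ref{lem: net}, no vector field $C^1$-close to $X$ has an immersed torus tangent to either of its invariant plane fields. Lemma \ref{lem: prepared} now gives a prepared flow with no stable or unstable cycle, and Theorem \ref{thm: no cycles} applies.
\end{proof}

\subsection{Jointly taut pairs}
We use the following fact from \cite{Mit95} and \cite[\S 2.2]{ET98}. Let $\alpha_+$ and $\alpha_-$ be a positive and a negative contact form with transverse kernels. Then a vector field spanning $\ker \alpha_+ \cap \ker \alpha_-$ is projectively Anosov, and its invariant plane fields are, in some order,
\begin{equation}
\label{eqn: sectors}
\ker(f \alpha_+ + \alpha_-) \qquad \text{and} \qquad \ker(f' \alpha_+ - \alpha_-)
\end{equation}
for positive continuous functions $f$ and $f'$.

\begin{lemma}
\label{lem: torus}
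Let $\F_1$ and $\F_2$ be transverse co-orientable $C^1$ foliations which are not jointly taut. Then there is an open set $R \subset M$, saturated by $\F_1 \cap \F_2$, whose boundary is a non-empty union of embedded tori separating $R$ from the interior of its complement.
\end{lemma}

\begin{proof}
Choose co-orientations and a point $w$ which lies on no closed curve positively transverse to both foliations. Let $R$ be the set of endpoints of non-constant paths from $w$ which are positively transverse to both. It is open, and $w \in \partial R$.

There are local $C^1$ coordinates $(x,y,z)$ in which $\F_1$ and $\F_2$ are the level sets of $x$ and $y$, with the given co-orientations. If $R$ contains a point $(x_0, y_0, z_0)$, then it contains all nearby points with $x > x_0$ and $y > y_0$. Being open, $R$ is locally a union of such sets. So $R$ is saturated, and $\partial R$ is locally the product of a monotone curve with an interval. It is a closed two-sided surface foliated by curves, hence a union of tori.
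\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: foliations}]
The weak foliations of an Anosov flow are transverse and $C^1$ \cite{FH19}. The flow is expansive, and there is no expansive flow on a torus \cite{HS91}. By Lemma \ref{lem: torus}, the two foliations are jointly taut.

Conversely, let $\F_1$ and $\F_2$ be jointly taut, and defined by continuous $1$-forms $\alpha_1$ and $\alpha_2$. Lemma \ref{lem: net} applies to each of the two compact sets of planes
\[
\mathcal{P}_\pm = \{\ker(t\alpha_1 \pm (1-t)\alpha_2) : 0 \leq t \leq 1\}.
\]
Since $M \not\cong S^1 \times S^2$, the plane field $T\F_1$ is a $C^0$-limit of positive contact structures and $T\F_2$ is a $C^0$-limit of negative ones \cite{ET98, Bow16, KR17}. Close approximations are transverse, so they define a projectively Anosov flow. By (\ref{eqn: sectors}), its invariant plane fields lie in arbitrarily small neighbourhoods of $\mathcal{P}_+$ and $\mathcal{P}_-$. Hence no torus is tangent to either of them, and Theorem \ref{thm: no tori} applies.
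\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: novikov}]
By Theorem \ref{thm: foliations}, the pair is not jointly taut. Lemma \ref{lem: torus} provides the torus. It also provides two disjoint non-empty saturated open sets, so no leaf is dense.
\end{proof}

\subsection{Proof of Theorem \ref{thm: contact}}

\begin{proof}
Suppose that the forms exist, and let $X$ span $\ker \alpha_+ \cap \ker \alpha_-$. By (\ref{eqn: sectors}), $\omega_1$ is positive on one of the invariant plane fields of $X$ and $\omega_2$ is positive on the other. The same is true for all vector fields $C^1$-close to $X$. As the forms are exact, Stokes' theorem shows that none of these vector fields has an immersed torus tangent to $E^s$ or to $E^u$. Lemma \ref{lem: prepared} and Theorem \ref{thm: no cycles} then give an Anosov flow.

Conversely, let $X$ be Anosov. There are $C^1$ forms $\alpha_s$ and $\alpha_u$, with kernels $E^u$ and $E^s$ respectively, such that $L_X \alpha_s = r_s \alpha_s$ and $L_X \alpha_u = r_u \alpha_u$ for functions $r_s < 0 < r_u$ (see \cite{Hoz24}). Choose their signs so that the volume form $\Omega$ with $\iota_X \Omega = \alpha_s \wedge \alpha_u$ is positive. Then
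\[
\alpha_s \wedge d\alpha_u = -r_u \Omega, \qquad \alpha_u \wedge d\alpha_s = r_s \Omega, \qquad \alpha_s \wedge d\alpha_s = \alpha_u \wedge d\alpha_u = 0.
\]
It follows that $\alpha_\pm = \alpha_s \mp \alpha_u$, $\omega_1 = -d\alpha_u$ and $\omega_2 = d\alpha_s$ satisfy all the required conditions. These conditions persist when $\alpha_s$ and $\alpha_u$ are replaced by smooth $C^1$-approximations.
\end{proof}

\end{document}
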